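\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage[textwidth=15cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\S}{\mathbb{S}^2}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\Ad}{\mathscr{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
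\newcommand{\Q}{\mathsf{Q}}
\newcommand{\bd}{\mathrm{bd}}
\newcommand{\fo}{f^{\mathrm{out}}}
\newcommand{\fin}{f^{\mathrm{in}}}

\title{From hard rods to the Oseen-Frank energy:\\
a derivation of nematic elasticity with three constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gibbs measure of freely rotating hard rods, of length~$\eps$ and diameter~$D$, in a bounded container with anchoring at the wall. We prove that, as $\eps\to0$ with $D=o(\eps^7)$, the free energy and the large deviations of the rod density are governed by an explicit elastic energy. At all sufficiently large chemical potentials this is the Oseen-Frank energy, with three distinct constants $K_2<K_1=3K_2<K_3$, and the rods concentrate on its minimisers. This confirms the formal calculation of Straley from 1973. We also prove that Onsager's inhomogeneous functional, with the true excluded-volume kernel, $\Gamma$-converges to the same energy. At large chemical potential its minimisers converge uniformly away from the defects.
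\end{abstract}

\section{Introduction}

\subsection{Continuum and molecular models of nematics}

A nematic liquid crystal is a fluid of elongated particles whose axes share a preferred direction~$n$ over distances much greater than the particle size. Continuum theory assigns to a director field $n$, with values in~$\S$, the Oseen-Frank energy~\cite{Frank}
\begin{equation}\label{OF}
 \int \frac{K_1}{2}(\dv n)^2+\frac{K_2}{2}(n\cdot\curl n)^2
 +\frac{K_3}{2}|n\times\curl n|^2\d x .
\end{equation}
Symmetry dictates the form of~\eqref{OF}, and the splay, twist and bend constants are left as parameters. A basic problem of the subject is to deduce~\eqref{OF}, together with its constants, from the statistical mechanics of the particles.

The rigorous results on this problem start from a postulated mean-field functional. Liu and Wang~\cite{LW} obtained the one-constant energy as the large-domain limit of a non-local Maier-Saupe model. Taylor~\cite{Taylor} proved $\Gamma$-convergence for a class of anisotropic kernels. Canevari and Taylor~\cite{CT} then showed that minimisers converge locally uniformly away from the singular set of the limit. In these works the interaction acts on a finite-dimensional order parameter through a non-negative matrix kernel. When the order parameter is the Q-tensor, the limit has at most two independent Frank constants, a limitation that is pointed out in~\cite{CT}.

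The standard particle model of a nematic is Onsager's gas of long hard rods~\cite{Onsager}. Its kernel is repulsive, singular and of infinite rank, so it lies outside this framework. Its elastic constants were computed by formal gradient expansions by Priest~\cite{Priest} and Straley~\cite{Straley}; see also~\cite{PS,Odijk}. For thin rods the prediction is that $K_1=3K_2$, and that $K_3$ is much larger when the rods are strongly aligned. These calculations assume that the second virial approximation is accurate to the order of the elastic energy, and that the rods follow a slowly rotating copy of the homogeneous equilibrium. On the rigorous side, density functionals have been derived from particles in the low-density regime of the virial expansion~\cite{JKT} and for mean-field interactions~\cite{BG}. The homogeneous Onsager functional is studied in~\cite{Vollmer,Ball}.

In this paper we go from the hard-rod Gibbs measure to~\eqref{OF} in a single limit, with no ansatz on the distribution of the rods. To our knowledge, this is the first rigorous derivation of three-constant Frank elasticity from a particle system.

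\subsection{The hard-rod model and non-dimensionalisation}

Let $\Omega\subseteq\R^3$ be a bounded, smooth domain and $\Sigma:=\Omega\times\S$. A rod $a=(x,p)\in\R^3\times\S$ has axis $\{x+\eps tp\colon|t|\le1/2\}$. Two rods \emph{overlap}, written $a\sim b$, if their axes are at distance less than~$D$. We assume $0<D\le\eps\le1$ and set
\[
 \kappa:=\frac{D}{\eps},\qquad N:=\frac{1}{2D\eps^2}.
\]
Energies are measured in units of~$k_BT$. The activity is~$Ne^\mu$, where the chemical potential $\mu\in\R$ is fixed. In this scaling, the volume excluded by one rod contains of order one centres of other rods.

Anchoring is imposed by a locally finite set~$\xi$ of frozen rods with centres outside~$\Omega$. A finite set $\omega\subseteq\Sigma$ is \emph{admissible} if its rods overlap neither one another nor the rods of~$\xi$. Its empirical density is $\pi_\omega:=N^{-1}\sum_{a\in\omega}\delta_a$. A \emph{test functional} is a function of measures on~$\overline\Sigma$ of the form
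\[
 \Xi(\pi)=\chi\left(\int\phi_1\d\pi,\ \dots,\ \int\phi_m\d\pi\right),
 \qquad \chi \text{ Lipschitz},\quad \phi_i\in C(\overline\Sigma).
\]
For a function~$f$, we write $\Xi(f)$ for the value at the measure $f\d x\d p$ on~$\Sigma$. We define
\begin{equation}\label{Z}
 Z[\Xi]:=\sum_{k\ge0}\frac{(Ne^\mu)^k}{k!}\int_{\Sigma^k}
 \mathbf 1_{\{\omega\text{ admissible}\}}\,
 e^{-\Xi(\pi_\omega)/(2D)}\d a_1\cdots\d a_k,
 \qquad \omega=\{a_1,\dots,a_k\}.
\end{equation}
Then $Z[0]$ is the partition function, and $Z[\Xi]/Z[0]$ is the average of $e^{-\Xi/(2D)}$ in the Gibbs measure. A linear~$\Xi$ describes a weak external field.

The second virial approximation involves the following objects. Let $h(s):=s(\log s-1-\mu)$ and
\[
 \K g(p):=\int_{\S}|p\times q|\,g(q)\d q,\qquad
 Af(x,p):=\int_{-1/2}^{1/2}f(x+\eps tp,p)\d t,\qquad T:=A\K A .
\]
If $Nf$ is the density of the centres, then $NAf$ is the density of the points along the axes. Onsager's grand potential for thin rods is $N\int(h(f)+\frac12f\,Tf)$. We will prove, rather than assume, that it describes~\eqref{Z} to the required accuracy.

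\section{Technical assumptions and main results}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $X:=L^2(\S)$, and $(\cdot,\cdot)$ and $\|\cdot\|_2$ for those of $L^2(\R^3\times\S)$. A function $f(x,p)$ is also regarded as a map $\R^3\to X$.

\paragraph{The bulk potential and the boundary datum.}
For $g\ge0$ on~$\S$, let
\[
 \psi_b(g):=\int_{\S}h(g)\d p+\frac12\langle g,\K g\rangle+c_0,
 \qquad \NN:=\psi_b^{-1}(0),
\]
where $c_0$ is chosen so that $\inf\psi_b=0$. The elements of~$\NN$ are the homogeneous ground states. Our only standing assumption concerns the boundary datum $f_\bd\colon\R^3\to\NN$:
\begin{equation}\label{BD}\tag{BD}
 f_\bd-g_\infty\in H^1(\R^3,X)\text{ has compact support, for some }g_\infty\in\NN.
\end{equation}
We put $\fo:=f_\bd\mathbf 1_{\R^3\setminus\Omega}$. The frozen rods~$\xi$ are a sample of the Poisson process of intensity~$N\fo$.

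\paragraph{The admissible class and an equivalent expression for the free energy.}
For $f\ge0$ equal to~$g_\infty$ outside a bounded set, the rescaled Onsager functional is
\[
 E_\eps(f):=\frac1{\eps^2}\int_{\R^3}
 \left(\int_{\S}h(f)\d p+\frac12\langle Af,\K Af\rangle+c_0\right)\d x .
\]
The integrand vanishes for large~$|x|$. We let $\Ad$ be the set of non-negative $f\in L^1_{\mathrm{loc}}$ with $f=f_\bd$ outside~$\Omega$, and we put $C_\eps:=E_\eps(\fo)$. Since $A$ preserves integrals in~$x$, for bounded~$f$ we have
\begin{equation}\label{split}
 E_\eps(f)=\int_{\R^3}e_\eps(f)\d x,\qquad
 e_\eps(f):=\underbrace{\frac1{\eps^2}\int_{\S}\big(Ah(f)-h(Af)\big)\d p}_{=:J_\eps(f)}
 +\frac{\psi_b(Af)}{\eps^2}.
\end{equation}
Both terms are non-negative, the first by Jensen's inequality. Thus the whole interaction goes into a bulk potential, and the elasticity comes from the entropy. At a formal level, this view of rod elasticity is developed by Creyghton and Mulder~\cite{CM}, following Fukuda and Yokoyama. The limit functional is
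\begin{equation}\label{E0}
 E_0(f):=\frac1{24}\int_{\R^3}\int_{\S}\frac{|p\cdot\nabla_xf|^2}{f}\d p\d x
 \qquad\text{for }f\in\Ad_0:=\Ad\cap H^1_{\mathrm{loc}}(\R^3,\NN),
\end{equation}
and $E_0:=+\infty$ on $\Ad\setminus\Ad_0$. The contribution of $\R^3\setminus\Omega$ to~\eqref{E0} is a constant.

\paragraph{Main results.}
The first theorem identifies~$E_0$ as the macroscopic free energy of the rods.

\begin{mainthm}[Elastic limit of hard rods]\label{th:rods}
Let $\mu\in\R$, assume~\eqref{BD}, and let $\eps\to0$ with $D=o(\eps^7)$. Then, for every test functional~$\Xi$,
\[
 -2D\log Z[\Xi]+C_\eps\longrightarrow\min_{\Ad_0}\,(E_0+\Xi)
\]
in mean with respect to~$\xi$. Moreover, let $\mathcal U$ be a weak-$*$ neighbourhood of the set of minimisers of~$E_0$, regarded as measures on~$\overline\Sigma$. There is $c>0$ such that, with probability tending to one, the Gibbs measure of $\{\pi_\omega\notin\mathcal U\}$ is at most~$e^{-c/D}$.
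\end{mainthm}

\begin{mainthm}[Frank constants]\label{th:Frank}
There is $\mu_0$ such that the following holds for $\mu\ge\mu_0$. The set~$\NN$ consists of the functions $g_n(p)=\gamma(p\cdot n)$, $n\in\S$, for a single even, positive, non-constant profile~$\gamma$. Every $f\in\Ad_0$ has the form $f(x,\cdot)=g_{n(x)}$ with $n\in H^1_{\mathrm{loc}}(\R^3,\S)$, and $E_0(f)$ is the Oseen-Frank energy~\eqref{OF} of~$n$, with
\begin{equation}\label{Ki}
 K_1=3K_2,\qquad
 K_2=\frac{\pi}{48}\int_{-1}^1\frac{\gamma'(t)^2}{\gamma(t)}(1-t^2)^2\d t,\qquad
 K_3=\frac{\pi}{12}\int_{-1}^1\frac{\gamma'(t)^2}{\gamma(t)}\,t^2(1-t^2)\d t .
\end{equation}
We have $0<K_2<K_1<K_3$, and $K_3/K_1\to+\infty$ as $\mu\to+\infty$.
\end{mainthm}

In physical units, the Frank constants are $k_BT\,K_i/(2D)$. In the setting of Theorem~\ref{th:Frank}, assumption~\eqref{BD} allows any anchoring in $H^{1/2}(\partial\Omega,\S)$, by the extension theorem in~\cite[Theorem~6.2]{HL}. In particular, it allows data that force point defects.

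The other two theorems concern Onsager's functional. They are the counterparts, for the excluded-volume kernel, of the main results of~\cite{Taylor} and~\cite{CT}.

\begin{mainthm}[$\Gamma$-convergence]\label{th:Gamma}
Let $\mu\in\R$ and assume~\eqref{BD}. As $\eps\to0$, the functionals $E_\eps$ on~$\Ad$ $\Gamma$-converge to~$E_0$ in $L^1(\Sigma)$, and sequences of bounded energy are precompact. Minimisers of~$E_\eps$ exist and converge, up to subsequences, to minimisers of~$E_0$.
\end{mainthm}

We define the excess of~$f$ on a ball by
\[
 \X(x_0,r):=\frac1r\int_{B_r(x_0)}e_\eps(f)
 +\min_{g\in\NN}\frac1{r^3}\int_{B_r(x_0)}\|f-g\|^2 .
\]

\begin{mainthm}[Uniform regularity and convergence]\label{th:unif}
Let $\mu\ge\mu_0$ and assume~\eqref{BD}. There are positive $\eta,\eps_*,\alpha,C$, depending only on~$\mu$, with the following property. If $f$ minimises $E_\eps$ in~$\Ad$, $B_{r_0}(x_0)\subseteq\Omega$, $\eps\le\eps_*r_0$ and $\X(x_0,r_0)\le\eta$, then
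\begin{equation}\label{holder}
 \min_{g\in\NN}\|f-g\|_{L^\infty(B_r(x)\times\S)}\le C(r/r_0)^\alpha
 \qquad\text{whenever }B_r(x)\subseteq B_{r_0/2}(x_0),\ r\ge\eps .
\end{equation}
If minimisers $f_\eps$ converge in $L^1$ to $g_{n_0}$, then they converge in $L^\infty(F\times\S)$ for every compact set $F\subseteq\Omega\setminus S[n_0]$, where
\[
 S[n_0]:=\Big\{x\in\Omega\colon\liminf_{r\to0}\frac1r\int_{B_r(x)}|\nabla n_0|^2>0\Big\}.
\]
\end{mainthm}

The singular set $S[n_0]$ is relatively closed and has zero length~\cite{HKL}.

Besides~\eqref{split}, the proofs rest on two ideas. The first concerns compactness. The term $J_\eps$ controls the variation of $f(\cdot,p)$ only in the direction~$p$, and the limit density vanishes on some non-zero gradients. We recover the missing derivatives from a non-linear Korn-type inequality (Proposition~\ref{prop:Korn}), in which velocity averaging~\cite{GLPS} is closed by the equation for the ground states. The second concerns the particles. We build the Gibbs measure by depositing rods one at a time. The volume that remains available is then a martingale times the exponential of a linear functional of the deposition rate. This gives the second virial approximation with an error $O(\kappa^{1/3})$ at every~$\mu$, and the condition $D=o(\eps^7)$ says exactly that $\kappa^{1/3}=o(\eps^2)$. Theorem~\ref{th:unif} is proved by blow-up, in the manner of~\cite{HKL,Luckhaus,CL,CT}.

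\begin{remark}
The aspect ratio in Theorem~\ref{th:rods} grows as a power of the size of the container, and we do not expect the exponent~$7$ to be optimal. We make no claim about the infinite-volume limit at fixed aspect ratio. The restriction $\mu\ge\mu_0$ is needed only to describe the homogeneous ground states. The calculation leading to~\eqref{Ki} is valid whenever $\NN$ is the orbit of one non-constant, axially symmetric function.
\end{remark}

\section{Preliminary results}

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of~$\eps$ and~$D$, and $a\asymp b$ if $a\lesssim b\lesssim a$. We fix a standard mollifier~$\varphi_\tau$, supported in~$B_\tau$. Convolutions and Fourier transforms are taken in~$x$.

\subsection{The Euler-Lagrange equations}

The operator~$A$ is the Fourier multiplier $s(k,p):=\sinc(\eps k\cdot p/2)$. At frequency~$k$, the operator~$T$ has kernel $|p\times q|\,s(k,p)s(k,q)$. The Hilbert-Schmidt norm of this kernel is at most
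\begin{equation}\label{HS}
 \int_{\S}s(k,p)^2\d p\lesssim\frac1{1+\eps|k|}.
\end{equation}
By truncating in~$k$, we see that $T\mathbf 1_\Sigma$ is a norm limit of Hilbert-Schmidt operators. Hence it is compact on~$L^2$. Let
\[
 m_0:=\exp(\mu-4\pi e^\mu),\qquad \CC:=\{g\in X\colon m_0\le g\le e^\mu\}.
\]

\begin{proposition}\label{prop:EL}
The set $\NN$ is a non-empty subset of~$\CC$, compact in~$C(\S)$. Its elements are smooth, even, and satisfy $g=e^{\mu-\K g}$. The functional $E_\eps$ has minimisers in~$\Ad$. They take values in~$\CC$ and satisfy
\begin{equation}\label{EL}
 f=e^{\mu-Tf}\qquad\text{a.e. in }\Sigma.
\end{equation}
\end{proposition}
\begin{proof}
The kernel of~$T$ is non-negative and $h$ is strictly increasing on $[e^\mu,+\infty)$. So replacing $f$ by $\min(f,e^\mu)$ strictly lowers the energy, unless $f\le e^\mu$. On the set $\{0\le f\le e^\mu\}$, the entropy is weakly lower semicontinuous and the interaction is weakly continuous. Thus minimisers exist.

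Let $f$ be a minimiser and $f'\in\Ad$ be bounded. We compare $f$ with $f+t(f'-f)$, use the convexity of~$h$ and let $t\to0$. This shows that $f$ minimises $f'\mapsto\int_\Sigma(h(f')+f'\,Tf)$. Pointwise minimisation gives~\eqref{EL}, and $0\le Tf\le4\pi e^\mu$ gives the bounds.

The same argument applies to~$\psi_b$. The operator~$\K$ maps bounded functions to even Lipschitz functions, and it commutes with rotations. This gives compactness and, by induction, smoothness.
\end{proof}

For $g\in\NN$ and bounded $g'\ge0$, Taylor's formula and $h'(g)=-\K g$ give
\begin{equation}\label{taylor}
 \psi_b(g')=\int_{\S}\frac{(g'-g)^2}{2\vartheta}\d p
 +\frac12\langle g'-g,\K(g'-g)\rangle,
\end{equation}
with $\vartheta(p)$ between $g(p)$ and~$g'(p)$. Distances to~$\NN$ are taken in~$X$.

\begin{lemma}\label{lem:bulk}
\emph{(i)} If $g_j\ge0$ are uniformly bounded and $\psi_b(g_j)\to0$, then $\dist(g_j,\NN)\to0$.

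\emph{(ii)} For $g\in\CC$, we have $\psi_b(g)\lesssim\dist^2(g,\NN)$.

\emph{(iii)} For $g,g'\in X$, we have $\|g-g'\|\lesssim\|\K(g-g')\|+\dist(g,\NN)+\dist(g',\NN)$.
\end{lemma}
\begin{proof}
In (i), any weak limit point~$g$ belongs to~$\NN$. Since $\K$ is compact, \eqref{taylor} shows that the convergence is strong. Statement (ii) follows from~\eqref{taylor}. If $g,g'\in\NN$, their equation gives $|g-g'|\le e^\mu|\K(g-g')|$. This implies (iii), by passing to nearest points.
\end{proof}

\subsection{A Korn-type inequality}

We introduce
\[
 d_\eps(f):=\frac1{\eps^2}\int_{\S}\big(A(f^2)-(Af)^2\big)\d p
 =\frac1{2\eps^2}\int_{\S}\iint\big|f(x+\eps tp,p)-f(x+\eps t'p,p)\big|^2\d t\d t'\d p,
\]
where $t,t'\in[-1/2,1/2]$. Since $h''(s)=1/s$, we have
\begin{equation}\label{Jd}
 J_\eps(f)\ge\frac{d_\eps(f)}{2M}\ \text{ if }0\le f\le M,\qquad
 J_\eps(f)\le\frac{d_\eps(f)}{2m_0}\ \text{ if }f\ge m_0 .
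\end{equation}
For $v\in L^2(\R^3\times\S)$, Plancherel's theorem and the bounds $(1-s)^2\lesssim1-s^2\asymp\min(\eps^2(k\cdot p)^2,1)$ give
\begin{equation}\label{dFourier}
 \eps^{-2}\|v-Av\|_2^2\lesssim\int_{\R^3}d_\eps(v)
 \asymp\iint\min\big((k\cdot p)^2,\eps^{-2}\big)|\hat v|^2\d k\d p .
\end{equation}
We measure oscillation in all directions, at scale~$\tau$, by
\[
 [v]_\tau^2:=\tau^{-2}\fint_{B_\tau}\|v(\cdot+y)-v\|_2^2\d y
 \asymp\int\min(|k|^2,\tau^{-2})\|\hat v(k)\|^2\d k .
\]
The Fourier expression shows that
\begin{equation}\label{moll}
 \|\nabla(\varphi_\tau*v)\|_2+\tau^{-1}\|v-\varphi_\tau*v\|_2\lesssim[v]_\tau .
\end{equation}

\begin{proposition}\label{prop:Korn}
Let $\tau\ge\eps$. Let $\zeta\colon\R^3\to[0,1]$ be Lipschitz with compact support, and let $O$ be the $\tau$-neighbourhood of its support. For $f\in L^2_{\mathrm{loc}}(\R^3,X)$ and $g\in X$, the function $v:=\zeta(f-g)$ satisfies
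\begin{align}
 \int_{\R^3}d_\eps(v)&\lesssim\int_O\Big(d_\eps(f)+\|\nabla\zeta\|_\infty^2\|f-g\|^2\Big),\label{cutoff}\\
 [v]_\tau^2&\lesssim\int_O\Big(d_\eps(f)+\tau^{-2}\dist^2(f,\NN)
 +\|\nabla\zeta\|_\infty^2\|f-g\|^2\Big).\label{Korn}
\end{align}
The constants depend only on~$\mu$.
\end{proposition}
\begin{proof}
We use the identity
\[
 v(x+y)-v(x)=\zeta(x)\big(f(x+y)-f(x)\big)+\big(\zeta(x+y)-\zeta(x)\big)\big(f(x+y)-g\big).
\]
Applied along each direction~$p$, it gives~\eqref{cutoff}. Combined with Lemma~\ref{lem:bulk}(iii), it gives
\begin{equation}\label{K1}
 [v]_\tau^2\lesssim[\K v]_\tau^2
 +\int_O\Big(\tau^{-2}\dist^2(f,\NN)+\|\nabla\zeta\|_\infty^2\|f-g\|^2\Big).
\end{equation}
Now $\|\K\hat v(k)\|\lesssim\int_{\S}|\hat v(k,p)|\d p$. Fix $\delta\in(0,1)$. The band $\{p\colon|k\cdot p|\le\delta|k|\}$ has area~$4\pi\delta$. Outside this band, $\min(|k|^2,\tau^{-2})\le\delta^{-2}\min((k\cdot p)^2,\eps^{-2})$. The Cauchy-Schwarz inequality on each of the two regions and~\eqref{dFourier} yield
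\[
 [\K v]_\tau^2\lesssim\delta\,[v]_\tau^2+\delta^{-2}\int_{\R^3}d_\eps(v).
\]
We insert this in~\eqref{K1} and choose $\delta$ small enough to absorb the first term, which is finite.
\end{proof}

\subsection{Localised $\Gamma$-convergence}

\begin{proposition}\label{prop:liminf}
Let $\eps\to0$ along a sequence. Let $f_\eps\ge0$ be uniformly bounded, equal to~$g_\infty$ outside a fixed ball, and such that $\sup E_\eps(f_\eps)<+\infty$. Then a subsequence converges in~$L^2$ to some $f\in H^1_{\mathrm{loc}}(\R^3,\NN)$. Along it, for every open set $O\subseteq\R^3$,
\begin{equation}\label{liminf}
 \frac1{24}\int_O\int_{\S}\frac{|p\cdot\nabla f|^2}{f}\le\liminf_{\eps\to0}\int_OJ_\eps(f_\eps).
\end{equation}
\end{proposition}
\begin{proof}
Let $v_\eps:=f_\eps-g_\infty$. By~\eqref{split}, \eqref{Jd} and~\eqref{dFourier}, the integrals $\int d_\eps(f_\eps)$ are bounded and $f_\eps-Af_\eps\to0$ in~$L^2$. Since $\int\psi_b(Af_\eps)\to0$, Lemma~\ref{lem:bulk}(i) shows that $\dist(f_\eps,\NN)\to0$ in measure, and so in~$L^2$. We apply~\eqref{Korn} with $\zeta=1$ on a large ball, and obtain
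\begin{equation}\label{tau}
 \limsup_{\eps\to0}\,[v_\eps]_\tau\le C\qquad\text{for every }\tau>0 .
\end{equation}
Since $\NN$ is compact, there is a finite-rank orthogonal projection $R_\tau$ of~$X$ with $\|g-R_\tau g\|\le\tau$ on~$\NN$. By~\eqref{moll}, $\limsup\|v_\eps-R_\tau(\varphi_\tau*v_\eps)\|_2\lesssim\tau$. For fixed~$\tau$, the sequence $R_\tau(\varphi_\tau*v_\eps)$ is precompact. Hence $v_\eps$ is precompact. Any limit~$f$ of~$f_\eps$ takes values in~$\NN$, and it belongs to $H^1_{\mathrm{loc}}$ by~\eqref{tau}.

For~\eqref{liminf} we use mollification, as in~\cite{Brezis}. We can write
\[
 J_\eps(f)=\frac1{\eps^2}\int_{\S}\int_{-1/2}^{1/2}
 f(x+\eps tp,p)\log\frac{f(x+\eps tp,p)}{Af(x,p)}\d t\d p ,
\]
and $(a,b)\mapsto a\log(a/b)$ is convex. Therefore $J_\eps(\varphi_\tau*f_\eps)\le\varphi_\tau*J_\eps(f_\eps)$. Take a subsequence that realises the lower limit and such that $f_\eps(\cdot,p)\to f(\cdot,p)$ in~$L^2$ for a.e.~$p$. For such~$p$, the functions $\varphi_\tau*f_\eps(\cdot,p)$ converge in~$C^2$ to $\varphi_\tau*f(\cdot,p)\ge m_0$. Taylor's formula, the identity $\int t^2\d t=1/12$ and Fatou's lemma give
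\[
 \frac1{24}\int_{O'}\int_{\S}\frac{|p\cdot\nabla(\varphi_\tau*f)|^2}{\varphi_\tau*f}
 \le\liminf_{\eps\to0}\int_OJ_\eps(f_\eps)
 \qquad\text{if }O'+B_\tau\subseteq O.
\]
We let $\tau\to0$ and then let $O'$ increase to~$O$.
\end{proof}

\begin{proposition}\label{prop:limsup}
If $f\in\Ad_0$, then $E_\eps(f)\to E_0(f)$.
\end{proposition}
\begin{proof}
Since $f-g_\infty\in H^1(\R^3,X)$, we have
\[
 \eps^{-1}\big(f(x+\eps tp,p)-f(x,p)\big)\to t\,p\cdot\nabla f\qquad\text{in }L^2(\mathrm dx\d p\d t).
\]
Integration in~$t$ gives $\eps^{-1}(Af-f)\to0$ in~$L^2$. So the bulk term tends to zero, by Lemma~\ref{lem:bulk}(ii). Moreover,
\[
 Ah(f)-h(Af)=\int_{-1/2}^{1/2}\frac{\big(f(x+\eps tp,p)-Af(x,p)\big)^2}{2\vartheta_\eps}\d t,
\]
where $\vartheta_\eps\ge m_0$ and $\vartheta_\eps\to f$ in measure. The claim follows.
\end{proof}

\subsection{The ground states at high density}

Let $\lambda:=e^{\mu/3}$. For large~$\mu$ the ground states concentrate on caps of radius~$1/\lambda$; this is the scaling found formally by van Roij and Mulder~\cite{RM}. The limit problem is planar. We study it by means of McCann's displacement convexity~\cite{McCann}.

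\begin{lemma}\label{lem:plane}
Let $U\colon\R^2\to\R$ be Lipschitz, with $U\ge c|y|-C$ for some $c>0$. Suppose that $U=2|\cdot|*G$, where $G:=e^{-U}$.

\emph{(i)} We have $\nabla^2U>0$, and any other such function is a translate of~$U$.

\emph{(ii)} If $|z|\le C(1+|y|)$ and $z=-2|\cdot|*(Gz)$, then $z=b\cdot\nabla U$ for some $b\in\R^2$.
\end{lemma}
\begin{proof}
The Hessian~$H$ of~$|\cdot|$ is locally integrable and non-negative, and the kernel of~$H(y)$ is~$\R y$. So $U$ is smooth, by induction, and $\nabla^2U=2H*G>0$.

Let $G'$ be another solution. The function $G'_t(y):=t^3G'(ty)$ satisfies
\begin{equation}\label{scale}
 \log G'_t+2|\cdot|*G'_t=3\log t .
\end{equation}
Choose $t$ so that $G'_t$ and~$G$ have the same mass. By the theorems of Brenier and McCann, there is a convex function~$\Phi$ whose gradient transports~$G$ to~$G'_t$, and $G=G'_t(\nabla\Phi)\det\nabla^2\Phi$ a.e. Here $\nabla^2\Phi$ is the absolutely continuous part of the Hessian~\cite[Theorem~4.4]{McCann}. We have $\log\det\nabla^2\Phi\le\tr\nabla^2\Phi-2$, and $\tr\nabla^2\Phi$ is at most the distributional Laplacian of~$\Phi$. Since $|\nabla G|\lesssim G$ and $G|\nabla\Phi|\in L^1$, we may integrate by parts to get
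\[
 \int G'_t\log G'_t-\int G\log G=-\int G\log\det\nabla^2\Phi
 \ge-\int G\,\nabla U\cdot(\nabla\Phi-y).
\]
Equality holds only if $\nabla\Phi$ is a translation. By convexity of the norm,
\[
 \iint|y-y'|\,G'_t(y)G'_t(y')-\iint|y-y'|\,G(y)G(y')\ge\int G\,\nabla U\cdot(\nabla\Phi-y).
\]
Thus the sum of entropy and interaction is at least as large for~$G'_t$ as for~$G$. The constant in~\eqref{scale} plays no role in this argument, so the reverse inequality holds as well. Hence $G'_t$ is a translate of~$G$, and~\eqref{scale} forces $t=1$. This proves~(i).

In (ii), the function~$z$ lies in the kernel of the bounded symmetric form on~$L^2(G)$
\[
 \mathcal B(z_1,z_2):=\int Gz_1z_2+2\iint|y-y'|\,(Gz_1)(y)\,(Gz_2)(y').
\]
Differentiating~\eqref{scale} for $G'=G$ at $t=1$, we find that $z_0:=3-y\cdot\nabla U$ satisfies $z_0+2|\cdot|*(Gz_0)=3$. So $3\int Gz=\mathcal B(z,z_0)=0$.

Let $L\phi:=G^{-1}\dv(G\nabla\phi)$. The space $L(C_c^\infty)$ is dense among the functions of zero mean in~$L^2(G)$. Indeed, a function orthogonal to it solves $L\phi=0$, and it is constant by Caccioppoli's inequality (see~\cite{CFM}). For $\phi\in C_c^\infty$, Bochner's identity, $\nabla^2U=2H*G$ and two integrations by parts give
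\[
 \mathcal B(L\phi,L\phi)=\int G|\nabla^2\phi|^2
 +\iint G(y)G(y')\,H(y-y')\cdot\big(\nabla\phi(y)-\nabla\phi(y')\big)^{\otimes2}.
\]
If $L\phi_j\to z$, the left-hand side tends to zero, so $\nabla^2\phi_j\to0$ in $L^2_{\mathrm{loc}}$. Hence $\nabla\phi_j-b_j\to0$ in $H^1_{\mathrm{loc}}$ for some constants~$b_j$, and $-b_j\cdot\nabla U\to z$ in~$L^2_{\mathrm{loc}}$. This proves~(ii).
\end{proof}

\begin{proposition}\label{prop:ground}
For $\mu$ large enough, $\NN=\{g_n\colon n\in\S\}$ with $g_n(p)=\gamma(p\cdot n)$ and $\gamma$ non-constant. For $g\in\NN$, the kernel of $v\mapsto v/g+\K v$ in~$X$ is the tangent space $\mathrm T_g\NN$. Moreover,
\begin{equation}\label{coercive}
 \psi_b(g')\gtrsim\dist^2(g',\NN)\qquad\text{for }g'\in\CC .
\end{equation}
\end{proposition}
\begin{proof}
In Steps~1 and~2, the constants do not depend on~$\mu$.

\emph{Step 1 (Concentration).} Let $g\in\NN$, $U:=\K g$ and $\rho:=\int g$, so that $g=\lambda^3e^{-U}$. After a rotation, $g$ is \emph{normalised}, by which we mean that $U$ attains its minimum~$m$ at~$e_3$. The function $|p\times q|=|p\otimes p-q\otimes q|/\sqrt2$ satisfies the triangle inequality. Therefore
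\[
 \rho\,|p\times e_3|\le U(p)+m\le2U(p),\qquad
 |U(p)-U(q)|\le\rho\,|p\times q|,\qquad \langle g,U\rangle\le2\rho m .
\]
In particular $U\ge m/2+\rho|p\times e_3|/4$. Integrating~$g$ gives $\rho\lesssim\lambda^3e^{-m/2}\rho^{-2}$, that is, $\rho\lesssim\lambda e^{-m/6}$.

On the other hand, $\psi_b(g)=0$ means that $c_0=\rho+\frac12\langle g,U\rangle\le\rho(1+m)$. The function $\lambda^3\mathbf 1_{\{|p\times e_3|<\delta/\lambda\}}$ has mass $\rho'\asymp\delta^2\lambda$, and testing $\psi_b\ge0$ with it gives $c_0\ge\rho'-\rho'^2\delta/\lambda$. For a small fixed~$\delta$, this gives $c_0\gtrsim\lambda$. It follows that $m\lesssim1$ and $\rho\asymp\lambda$.

We use the coordinates $p(y):=\exp_{e_3}(y/\lambda)$, $|y|<\pi\lambda/2$. Since $g$ is even, the equation becomes
\[
 U(y)=2\int k_\lambda(y,y')\,e^{-U(y')}j_\lambda(y')\d y',\qquad
 k_\lambda:=\lambda|p(y)\times p(y')|,\quad j_\lambda:=\sinc(|y'|/\lambda).
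\]
Here $k_\lambda\le|y-y'|$ and $j_\lambda\le1$, and both bounds are attained in the limit $\lambda\to+\infty$. The functions~$U$ are uniformly Lipschitz in~$y$, and $|y|\lesssim U\lesssim1+|y|$. By the Ascoli-Arzel\`a theorem and Lemma~\ref{lem:plane}(i), they converge locally uniformly to the unique planar solution~$U_*$ that is minimal at the origin.

\emph{Step 2 (A linear problem).} Let $g,g'\in\NN$ be normalised and $\tilde g:=\int_0^1g^{1-t}g'^t\d t$. We claim that, for large~$\mu$, the only $z\in C^1(\S)$ with
\begin{equation}\label{lin}
 z=-\K(\tilde gz),\qquad \nabla z(e_3)=0
\end{equation}
is $z=0$. Suppose this fails along a sequence $\lambda\to+\infty$. Put $\tilde G:=\lambda^{-3}\tilde g\,j_\lambda\le e^{-c|y|}$, and scale~$z$ so that $\int(1+|y|)|z|\tilde G\d y=1$. The equation $z=-2\int k_\lambda\tilde Gz$ shows that $z$ is $2$-Lipschitz in~$y$ and that $|z|\le2(1+|y|)$. So a subsequence converges to a non-zero solution~$z_*$ of the equation in Lemma~\ref{lem:plane}(ii), and $z_*=b\cdot\nabla U_*$ with $b\ne0$. Since $\nabla_yk_\lambda(0,y')=-\cos(|y'|/\lambda)\,y'/|y'|$, dominated convergence gives $\nabla z_*(0)=0$. This contradicts $\nabla^2U_*(0)>0$.

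\emph{Step 3 (Conclusion).} The function $z=\K(g-g')$ solves~\eqref{lin}, so the normalised ground state is unique. It is therefore invariant under rotations about~$e_3$, and it is not constant by Step~1. Thus $\NN$ is as stated, and it is a smooth surface in~$X$.

Differentiating the equation for the ground states shows that $\mathrm T_g\NN$ is contained in the kernel of $v\mapsto v/g+\K v$. If $v$ is in this kernel, then $z:=v/g=-\K v$ is of class~$C^1$. By Step~2 with $g'=g$, the kernel has dimension at most two. So it equals~$\mathrm T_g\NN$.

Suppose that~\eqref{coercive} fails along a sequence $g'_j\in\CC$. By Lemma~\ref{lem:bulk}(i), $t_j:=\dist(g'_j,\NN)\to0$. After rotations, a fixed $g\in\NN$ is a nearest point for all~$j$. Up to a subsequence, $v_j:=(g'_j-g)/t_j$ converges weakly to some $v\perp\mathrm T_g\NN$. We divide~\eqref{taylor} by~$t_j^2$. Since $\vartheta_j\to g$ in measure, we get $\langle v,v/g+\K v\rangle\le0$. This form is non-negative because $g$ is a minimiser, so $v$ is in its kernel and $v=0$. But then $\K v_j\to0$, and~\eqref{taylor} gives $\liminf t_j^{-2}\psi_b(g'_j)\ge e^{-\mu}/2$. This is a contradiction.
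\end{proof}

\subsection{Sequential deposition of rods}

We define the exact excluded-volume operator and an averaging operator by
\[
 T_Dv(a):=N\int_{\{b\sim a\}}v(b)\d b,\qquad
 Pv(x,p):=\fint_{B_\ell(x)}v(y,p)\d y,\qquad \ell:=\kappa^{1/3}\eps .
\]
Both are symmetric.

\begin{lemma}\label{lem:TD}
The operator $T_D$ is bounded on $L^\infty$ and on~$L^2$, uniformly in~$\eps$ and~$D$. As operators on~$L^2$, we have $\|T_D-T\|\lesssim\kappa$ and $\|T(I-P)\|\lesssim\kappa^{1/3}$.
\end{lemma}
\begin{proof}
We have $(x,p)\sim(y,q)$ if and only if $y-x$ lies in the $D$-neighbourhood $\mathcal E_{p,q}$ of the parallelogram $\{\eps(tp+t'q)\colon|t|,|t'|\le1/2\}$. By Steiner's formula,
\[
 |\mathcal E_{p,q}|=2D\eps^2|p\times q|+2\pi D^2\eps+\tfrac43\pi D^3 .
\]
This gives the uniform bounds. The first term is the volume of the prism of height~$2D$ over the parallelogram, and this prism is contained in~$\mathcal E_{p,q}$. Let $\nu$ be the unit normal to the parallelogram. At frequency~$k$, the kernel of~$T_D$ is then
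\[
 |p\times q|\,s(k,p)\,s(k,q)\sinc(Dk\cdot\nu)+O(\kappa).
\]
Now $|1-\sinc(Dk\cdot\nu)|\le D|k|$, and the symbol of $I-P$ is at most $\ell|k|$ in modulus. Both estimates follow from~\eqref{HS}.
\end{proof}

A \emph{rate} is a measurable function $u(t,\omega,a)\ge0$, $t\in[0,1]$, that vanishes unless $a\in\Sigma$ and $\omega\cup\{a\}$ is admissible. It may depend on~$\xi$. All our rates are bounded independently of $\eps$, $D$ and~$\xi$. A rate defines a Markov jump process~$\omega_t$ with $\omega_0=\emptyset$, in which a rod is added at~$a$ with intensity $Nu_t(a)\d a\d t$, where $u_t:=u(t,\omega_{t-},\cdot)$. The expectation~$\E$ is taken over both~$\xi$ and this process.

The next lemma is a case of the stochastic control formula for Poisson functionals (see~\cite{BDM}). We include its short proof.

\begin{lemma}\label{lem:control}
For every test functional~$\Xi$,
\[
 -\frac1N\log Z[\Xi]=\min_u\,\E\left[\int_0^1\!\!\int_\Sigma h(u_t)\d a\d t
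 +\eps^2\,\Xi(\pi_{\omega_1})\,\Big|\,\xi\right].
\]
The minimum is attained by a rate that is bounded in terms of $\mu$ and~$\Xi$ only.
\end{lemma}
\begin{proof}
Define $Z_t(\omega)$ as in~\eqref{Z}, with activity $(1-t)Ne^\mu$ and with $\omega\cup\{a_1,\dots,a_k\}$ in place of $\{a_1,\dots,a_k\}$. Only finitely many terms are non-zero. We have $Z_0(\emptyset)=Z[\Xi]$ and, for admissible~$\omega$, $Z_1(\omega)=e^{-N\eps^2\Xi(\pi_\omega)}$. Let
\[
 u^*(t,\omega,a):=e^\mu\,\frac{Z_t(\omega\cup\{a\})}{Z_t(\omega)},
 \qquad\text{so that}\qquad -\partial_t\log Z_t(\omega)=N\int_\Sigma u^*\d a .
\]
An additional rod adds constraints, and it changes $N\eps^2\Xi$ by at most~$C\eps^2$. So $u^*\le e^{\mu+C}$, and $u^*$ is a rate. For any rate~$u$, Dynkin's formula for $-\log Z_t(\omega_t)$ gives
\[
 -\frac1N\log Z[\Xi]=\E\left[\int_0^1\!\!\int_\Sigma\big(u\log u^*-u^*-\mu u\big)
 +\eps^2\,\Xi(\pi_{\omega_1})\,\Big|\,\xi\right].
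\]
Finally, $u\log u^*-u^*\le u\log u-u$, with equality for $u=u^*$.
\end{proof}

Given a rate, let $V_t(a)$ be the indicator that $a$ overlaps no rod of $\xi\cup\omega_t$. We set
\[
 \bar u_t:=\int_0^tu_{t'}\d t',\qquad \Lambda_t:=T_D(\fo+\bar u_t),\qquad
 w_t:=\begin{cases}V_te^{\Lambda_t}&\text{in }\Sigma,\\ 1&\text{outside }\Sigma.\end{cases}
\]
These functions are uniformly bounded. The next lemma says that the fraction of available volume is close to~$e^{-\Lambda_t}$, whatever the rate.

\begin{lemma}\label{lem:mart}
We have $\E w_t=1$. For every deterministic bounded function~$\phi$,
\begin{equation}\label{var}
 \E\big\|P\big(\phi(w_t-1)\big)\big\|_2^2\lesssim\kappa^{2/3}\|\phi\|_\infty^2 .
\end{equation}
Moreover, $\E|\Xi(\pi_{\omega_1})-\Xi(\bar u_1)|\lesssim N^{-1/2}$ for every test functional~$\Xi$.
\end{lemma}
\begin{proof}
For a bounded set~$S$ of rods, let
\[
 M_t(S):=\mathbf 1_{\{(\xi\cup\omega_t)\cap S=\emptyset\}}\exp\left(N\int_S(\fo+\bar u_t)\right).
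\]
This process grows at the relative rate $N\int_Su_t$ and jumps to zero at the same rate, so it is a martingale. Its mean at $t=0$ is~$1$, because $\xi$ is a Poisson process. For $a\in\Sigma$ and $S_a:=\{b\sim a\}$ we have $w_t(a)=M_t(S_a)$, which proves the first claim. For $a,a'\in\Sigma$,
\[
 w_t(a)w_t(a')=M_t(S_a\cup S_{a'})\exp\left(N\int_{S_a\cap S_{a'}}(\fo+\bar u_t)\right).
\]
Since $N|S_a|\lesssim1$, we deduce
\[
 0\le\operatorname{Cov}\big(w_t(a),w_t(a')\big)\lesssim N|S_a\cap S_{a'}| .
\]
Take $a'=(y',p)$ and average over $y'\in B_\ell(x)$. For fixed~$b$, the set of~$y'$ with $(y',p)\sim b$ lies in a slab of width~$2D$. So the average of the right-hand side is at most $CN|S_a|\,D/\ell\lesssim\kappa^{2/3}$. This bounds the variance of $P(\phi(w_t-1))$ at each point. As this function has bounded support, \eqref{var} follows.

Finally, $\int\phi_i\d\pi_{\omega_t}-(\bar u_t,\phi_i)$ is a martingale that starts at zero and has variance $N^{-1}\E(\bar u_t,\phi_i^2)$. This gives the last claim.
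\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{th:Frank} and Theorem~\ref{th:Gamma}}

We denote the Q-tensor of $g\in X$ by $\Q g:=\int_{\S}(p\otimes p-I/3)\,g\d p$. It belongs to the space $\mathrm{Sym}_0(3)$ of traceless symmetric matrices.

\begin{proof}[Proof of Theorem~\ref{th:Frank}]
Proposition~\ref{prop:ground} describes~$\NN$. By symmetry $\Q g_n=s_0(n\otimes n-I/3)$, and $s_0>0$ for large~$\mu$ because $g_n$ concentrates near~$\pm n$. Hence $\Q$ is a diffeomorphism from~$\NN$ onto the projective plane $\MM:=\Q(\NN)$. An $H^1$ map from a ball into~$\MM$ lifts to an $H^1$ map into~$\S$~\cite{BZ}. So $f\in\Ad_0$ has the form~$g_{n(x)}$, where $n\in H^1_{\mathrm{loc}}(\R^3,\S)$ is constant outside a ball.

Write $p=tn+\sqrt{1-t^2}\,e$, with $e$ a unit vector orthogonal to~$n$. Let $S$ be the symmetric part of the restriction of~$\nabla n$ to~$n^\perp$, and let $b:=(n\cdot\nabla)n$. Then
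\[
 p\cdot\nabla f=\gamma'(t)\left((1-t^2)\,e\cdot Se+t\sqrt{1-t^2}\,e\cdot b\right).
\]
The average of the square over~$e$ is
\[
 \gamma'(t)^2\left(\frac{(1-t^2)^2}{8}\big((\tr S)^2+2|S|^2\big)+\frac{t^2(1-t^2)}{2}|b|^2\right).
\]
We have $\tr S=\dv n$, $|b|=|n\times\curl n|$ and $2|S|^2=2\tr((\nabla n)^2)+(n\cdot\curl n)^2$. Therefore
\[
 (\tr S)^2+2|S|^2=3(\dv n)^2+(n\cdot\curl n)^2+2\big(\tr((\nabla n)^2)-(\dv n)^2\big).
\]
The last term is a null Lagrangian, and its integral over~$\R^3$ is zero. Multiplying by $2\pi/(24\gamma)$ and integrating in~$t$, we obtain~\eqref{OF} with the constants~\eqref{Ki}. They are positive because $\gamma$ is not constant.

With $g=g_{e_3}$ and $U=\K g$, the constants can be written as
\[
 K_2=\frac1{96}\int_{\S}g\,|\nabla_pU|^2|p\times e_3|^2\d p,\qquad
 K_3=\frac1{24}\int_{\S}g\,|\nabla_pU|^2(p\cdot e_3)^2\d p .
\]
By Step~1 of Proposition~\ref{prop:ground}, $g\le\lambda^3e^{-c\lambda|p\times e_3|}$ and $|\nabla_pU|\le C\lambda$. Hence $K_2\le C\lambda$. The cap $|y|\le1$ contributes at least $c\lambda^3\int_{|y|\le1}|\nabla_yU|^2$ to~$K_3$. This integral stays away from zero, since $U\to U_*$ uniformly on the cap and $U_*$ is strictly convex. Thus $K_3/K_1\ge c\lambda^2$.
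\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Gamma}]
Let $f_\eps\in\Ad$ have bounded energy, and let $\tilde f_\eps:=\min(f_\eps,e^\mu)\in\Ad$. Then
\[
 E_\eps(f_\eps)\ge E_\eps(\tilde f_\eps)+\frac1{\eps^2}\int_{\{f_\eps>e^\mu\}}\big(h(f_\eps)-h(e^\mu)\big).
\]
Both terms are non-negative, and $h$ is strictly convex with minimum at~$e^\mu$. So $f_\eps-\tilde f_\eps\to0$ in~$L^1$. Compactness and the lower bound follow from Proposition~\ref{prop:liminf}, applied to~$\tilde f_\eps$. The upper bound is Proposition~\ref{prop:limsup}. The statement on minimisers follows from these facts and Proposition~\ref{prop:EL}.
\end{proof}

As usual, Theorem~\ref{th:Gamma} implies that the sublevel sets of~$E_0$ are compact in~$L^1(\Sigma)$. In particular, $E_0+\Xi$ attains its minimum.

\subsection{Proof of Theorem~\ref{th:rods}}

Let $Y:=-2D\log Z[\Xi]+C_\eps$ and $Y_0:=\min(E_0+\Xi)$. We recall that $2D=(N\eps^2)^{-1}$ and $\kappa^{1/3}=o(\eps^2)$. We extend the functions~$\phi_i$ in the definition of~$\Xi$ by zero, so that $\|P\phi_i-\phi_i\|_2\to0$.

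For bounded~$v$ with compact support, put $I(g_\infty+v):=(v,\K g_\infty)+\frac12(v,Tv)$. Then
\begin{equation}\label{diffE}
 \eps^2\big(E_\eps(f)-C_\eps\big)=\int\big(h(f)-h(\fo)\big)+I(f)-I(\fo).
\end{equation}
If $v$ is uniformly bounded and supported in~$\Sigma$, Lemma~\ref{lem:TD} gives
\begin{align}
 I(\fo+v)-I(\fo)&=(v,T_D\fo)+\tfrac12(v,T_Dv)+O(\kappa),\label{I1}\\
 I\big(P(\fo+v)\big)&=I(\fo+v)+O(\kappa^{1/3}).\label{I2}
\end{align}
In~\eqref{I1} we have used that only the values of~$\fo$ near~$\Omega$ contribute. In~\eqref{I2} we have used that $P$ does not change the linear term of~$I$.

\medskip\noindent\emph{Step 1 (Lower bound).}
Let $u$ be the optimal rate of Lemma~\ref{lem:control}. Set $\tilde u_t:=\fo+u_t$ and
\[
 f:=P(\fo+\bar u_1)=\int_0^1P\tilde u_t\d t .
\]
For a.e.~$t$, we have $\log w_t=\Lambda_t$ wherever $u_t>0$. Since $w_t=1$ outside~$\Sigma$,
\[
 h(u_t)+h(\fo)=h(\tilde u_t)=\tilde u_t\log\frac{\tilde u_t}{w_t}-(1+\mu)\tilde u_t+u_t\Lambda_t ,
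\]
with the convention $0\log(0/0)=0$. By the convexity of $a\log(a/b)$ and the bound $\log b\le b-1$,
\[
 P\left(\tilde u_t\log\frac{\tilde u_t}{w_t}\right)
 \ge P\tilde u_t\log\frac{P\tilde u_t}{Pw_t}
 \ge P\tilde u_t\log P\tilde u_t-C|P(w_t-1)| .
\]
The operator~$P$ preserves integrals, and $\int_0^1h(P\tilde u_t)\d t\ge h(f)$. Therefore
\[
 \int_0^1\!\!\int_\Sigma h(u_t)\ge\int\big(h(f)-h(\fo)\big)
 +\int_0^1(u_t,\Lambda_t)\d t-C\int_0^1\|P(w_t-1)\|_2\d t .
\]
Since $T_D$ is symmetric and $u_t=\partial_t\bar u_t$, the middle term equals $(\bar u_1,T_D\fo)+\frac12(\bar u_1,T_D\bar u_1)$. This is the second virial term. By~\eqref{diffE}--\eqref{I2} and~\eqref{var},
\[
 \frac1{\eps^2}\int_0^1\!\!\int_\Sigma h(u_t)+C_\eps\ge E_\eps(f)-R,
 \qquad R\ge0,\quad \E R\lesssim\frac{\kappa^{1/3}}{\eps^2}\to0 .
\]
Lemma~\ref{lem:mart} and $\|P\phi_i-\phi_i\|_2\to0$ give $\E|\Xi(\pi_{\omega_1})-\Xi(f)|\to0$.

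Every realisation of~$f$ is bounded by a fixed constant and equals~$Pf_\bd$ outside $\Omega+B_\ell$. By Proposition~\ref{prop:liminf}, any sequence of such functions with bounded energy has a limit point in~$\Ad_0$. Hence $E_\eps(f)+\Xi(f)\ge Y_0-o(1)$, uniformly over the realisations. Lemma~\ref{lem:control} now shows that $\E(Y-Y_0)_-\to0$.

\medskip\noindent\emph{Step 2 (Upper bound).}
Let $f\in\Ad_0$ minimise $E_0+\Xi$, and let $\fin:=f\mathbf 1_\Sigma$. We use the rate
\[
 u_t:=\fin\,V_{t-}\,e^{\bar\Lambda_t},\qquad \bar\Lambda_t:=T_D(\fo+t\fin).
\]
For a.e.~$t$ we have $u_t=\fin w_te^{\bar\Lambda_t-\Lambda_t}$, so
\begin{equation}\label{rem}
 u_t-\fin=\fin(w_t-1)+r_t,\qquad|r_t|\lesssim|\Lambda_t-\bar\Lambda_t|\,\mathbf 1_\Sigma .
\end{equation}
Lemma~\ref{lem:TD} gives $\|T_Dv\|_2\lesssim\kappa^{1/3}\|v\|_2+\|Pv\|_2$. Since $\Lambda_t-\bar\Lambda_t=\int_0^tT_D(u_{t'}-\fin)\d t'$, it follows from~\eqref{var} that
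\[
 \E\|r_t\|_2\lesssim\kappa^{1/3}+\int_0^t\E\|r_{t'}\|_2\d t'.
\]
By Gronwall's lemma, $\E\|r_t\|_2\lesssim\kappa^{1/3}$.

Now $h(u_t)=u_t(\log f+\bar\Lambda_t-1-\mu)$, and the factor in brackets is deterministic and bounded. Also $\E u_t=\fin+\E r_t$. Using~\eqref{diffE} and~\eqref{I1}, we obtain
\[
 \E\int_0^1\!\!\int_\Sigma h(u_t)
 =\int_\Sigma h(f)+\int_0^1(\fin,\bar\Lambda_t)\d t+O(\kappa^{1/3})
 =\eps^2\big(E_\eps(f)-C_\eps\big)+O(\kappa^{1/3}).
\]
By~\eqref{rem}, \eqref{var} and $\|P\phi_i-\phi_i\|_2\to0$, we have $\E|(\bar u_1-\fin,\phi_i)|\to0$. So $\E\,\Xi(\pi_{\omega_1})\to\Xi(f)$. Lemma~\ref{lem:control} and Proposition~\ref{prop:limsup} give $\limsup\E Y\le Y_0$. Together with Step~1, this proves that $\E|Y-Y_0|\to0$.

\medskip\noindent\emph{Step 3 (Concentration).}
The set of minimisers of~$E_0$ is compact. So there is a test functional $\Xi_1$, with values in~$[0,1]$, that vanishes near this set and equals~$1$ outside~$\mathcal U$. Since the sublevel sets of~$E_0$ are compact, $\min(E_0-c\,\Xi_1)=\min E_0$ for some $c>0$. The Gibbs measure of $\{\pi_\omega\notin\mathcal U\}$ is at most $e^{-c/(2D)}Z[-c\,\Xi_1]/Z[0]$. By the first part, the ratio of partition functions is at most $e^{c/(4D)}$ with probability tending to one.\qed

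\subsection{A decay lemma for the excess}

From now on $\mu\ge\mu_0$, and constants depend only on~$\mu$. The rescaling $x\mapsto x_0+rx$ turns minimisers of~$E_\eps$ into minimisers of~$E_{\eps/r}$, and it preserves the excess. So we work in $B_1\subseteq\Omega$, with $\eps\le1/100$, and write $\X(r):=\X(0,r)$.

Let $\Pi$ be the nearest-point projection onto~$\MM$. We fix a smooth map $\Theta\colon\mathrm{Sym}_0(3)\to C(\S)$ with bounded derivative and values in~$\CC$, such that $\Theta(\Q g)=g$ for $g\in\NN$. To construct it, we interpolate with a cut-off between $(\Q|_\NN)^{-1}\circ\Pi$ and a fixed element of~$\NN$. We set $Q_f:=\Q(\varphi_\eps*f)$ and
\[
 \tilde e_\eps(f,Q):=|\nabla Q|^2+\eps^{-2}\dist^2(Q,\MM)+\eps^{-2}\|f-\Theta(Q)\|^2 .
\]

\begin{lemma}\label{lem:compare}
Let $f$ take values in~$\CC$. Then
\begin{equation}\label{cmp1}
 \int_{B_{3/4}}\Big(\tilde e_\eps(f,Q_f)+\eps^{-2}\|f-Af\|^2
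 +\eps^{-2}\|f-\varphi_\eps*f\|^2\Big)\lesssim\X(1).
\end{equation}
Conversely, for every $Q\in H^1(B_{r+\eps},\mathrm{Sym}_0(3))$,
\begin{equation}\label{cmp2}
 \int_{B_r}e_\eps(f)\lesssim\int_{B_{r+\eps}}\tilde e_\eps(f,Q).
\end{equation}
\end{lemma}
\begin{proof}
By~\eqref{Jd}, \eqref{dFourier} and~\eqref{cutoff}, we have $\int_{B_{9/10}}\|f-Af\|^2\lesssim\eps^2\X(1)$. By~\eqref{coercive}, the same bound holds for $\dist^2(f,\NN)$. We now apply~\eqref{Korn} with $\tau=\eps$ and a cut-off between $B_{4/5}$ and~$B_{17/20}$. Together with~\eqref{moll}, this bounds $\nabla Q_f$ and $\eps^{-1}(f-\varphi_\eps*f)$ on~$B_{3/4}$. The remaining terms in~\eqref{cmp1} are controlled by
\[
 \dist(Q_f,\MM)+\|f-\Theta(Q_f)\|\lesssim\dist(f,\NN)+\|f-\varphi_\eps*f\| .
\]

For~\eqref{cmp2}, let $g\in\NN$ be such that $\Q g$ is nearest to~$Q(x)$. By~\eqref{Jd} and Lemma~\ref{lem:bulk}(ii),
\[
 e_\eps(f)(x)\lesssim\eps^{-2}\iint|f(x+\eps tp,p)-g(p)|^2\d t\d p .
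\]
Moreover,
\[
 |f(x+\eps tp,p)-g(p)|\lesssim|f-\Theta(Q)|(x+\eps tp,p)+|Q(x+\eps tp)-Q(x)|+\dist(Q(x),\MM).
\]
Integration in~$x$ gives the result.
\end{proof}

We will use Luckhaus' interpolation lemma~\cite{Luckhaus}, in the version with a potential term from~\cite{CL} and~\cite[Section~3.4]{CT}. We need only the case in which one of the two boundary maps is constant.

\begin{lemma}\label{lem:Luck}
There is $c>0$ with the following property. Let $r\in(1/2,1)$, $\sigma\in(0,1/4)$, $Q_0\in\MM$ and $Q\in H^1(\partial B_r,\mathrm{Sym}_0(3))$, with $\int_{\partial B_r}(|\nabla Q|^2+|Q-Q_0|^2)\le c\sigma^2$. Then $Q$ has an extension $Q'\in H^1(B_r)$, equal to~$Q_0$ in~$B_{r-\sigma}$, such that
\[
 \int_{B_r}|\nabla Q'|^2\lesssim\int_{\partial B_r}\Big(\sigma|\nabla Q|^2+\frac{|Q-Q_0|^2}{\sigma}\Big),\qquad
 \int_{B_r}\dist^2(Q',\MM)\lesssim\sigma\int_{\partial B_r}\dist^2(Q,\MM).
\]
\end{lemma}

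We recall the construction. One chooses a grid of mesh~$\sigma$ on~$\partial B_r$, on whose edges $Q$ is uniformly close to~$Q_0$. Over the edges one interpolates by $\Pi((1-t)\Pi Q+tQ_0)+(1-t)(Q-\Pi Q)$. The three-dimensional cells are filled by $0$-homogeneous extension.

\begin{lemma}\label{lem:hybrid}
There is $c>0$ such that, if $f$ is a minimiser, $\eps\le\sigma<1/4$ and $\X(1)\le c\sigma^2$, then
\[
 \int_{B_{1/2}}e_\eps(f)\lesssim\sigma\X(1)+\sigma^{-1}\min_{g\in\NN}\int_{B_1}\|f-g\|^2 .
\]
\end{lemma}
\begin{proof}
Let $g$ attain the minimum. By~\eqref{cmp1} and Fubini's theorem, there is $r\in(1/2,2/3)$ such that
\[
 \int_{\partial B_r}\tilde e_\eps(f,Q_f)+\frac1\eps\int_{B_{r+2\eps}\setminus B_r}\tilde e_\eps(f,Q_f)\lesssim\X(1),
 \qquad\int_{\partial B_r}|Q_f-\Q g|^2\lesssim\int_{B_1}\|f-g\|^2 .
\]
In~$B_r$, let $Q'$ be given by Lemma~\ref{lem:Luck} with $Q_0=\Q g$, and let $f':=\Theta(Q')$. Outside~$B_r$, let $Q':=Q_f$ and $f':=f$. Then $f'\in\Ad$, and $e_\eps(f')=e_\eps(f)$ outside~$B_{r+\eps}$. By minimality and~\eqref{cmp2},
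\[
 \int_{B_{1/2}}e_\eps(f)\le\int_{B_{r+\eps}}e_\eps(f')
 \lesssim\int_{B_{r+2\eps}}\tilde e_\eps(f',Q')
 \lesssim(\sigma+\eps)\X(1)+\sigma^{-1}\int_{B_1}\|f-g\|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:decay}
There are $\theta\in(0,1/4)$ and $\eta_1,\eps_1>0$ such that every minimiser with $\eps\le\eps_1$ and $\X(1)\le\eta_1$ satisfies $\X(\theta)\le\frac12\X(1)$.
\end{lemma}
\begin{proof}
Fix a small~$\theta$, and suppose that no $\eta_1,\eps_1$ work for it. Then there are minimisers~$f_j$ with $\eps_j\to0$, $\delta_j^2:=\X_j(1)\to0$ and $\X_j(\theta)>\delta_j^2/2$. Let $g_j\in\NN$ attain the minimum in~$\X_j(1)$. We may assume that $g_j\to g$. We write $Q_j:=Q_{f_j}$.

\emph{Step 1 (The blow-up limit).} By~\eqref{cmp1}, the maps $(Q_j-\Q g_j)/\delta_j$ are bounded in~$H^1(B_{3/4})$. A subsequence converges in~$L^2$ and a.e. to some~$z$. Also by~\eqref{cmp1}, both $\dist(Q_j,\MM)$ and $f_j-\Theta(Q_j)$ are $O(\eps_j\delta_j)$ in~$L^2(B_{3/4})$. Hence $z$ takes values in $\mathrm T_{\Q g}\MM$, and
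\[
 \frac{f_j-g_j}{\delta_j}\to v:=\mathrm D\Theta(\Q g)z\qquad\text{in }L^2(B_{3/4},X).
\]
The map~$v$ takes values in~$\mathrm T_g\NN$, and $\int_{B_{3/4}}\|v\|^2\le1$.

\emph{Step 2 (The limit equation).} Let $\zeta\in C_c^\infty(B_{3/4})$ and $\chi\in\mathrm T_g\NN$. Choose a smooth, compactly supported map $W\colon\mathrm{Sym}_0(3)\to C(\S)$ such that $W(\Q g')\in\mathrm T_{g'}\NN$ for all $g'\in\NN$, and $W(\Q g)=\chi$. We use the test function
\[
 \phi:=\zeta W(Q_j)=\zeta W(\Q g_j)+\phi',\qquad\text{where }\|\nabla\phi'\|_2\lesssim\delta_j .
\]
We drop the index~$j$ from $f$, $\eps$ and~$\delta$. Put $\psi_b'(g'):=\log g'-\mu+\K g'$. Equation~\eqref{EL} gives $(\psi_b'(Af),A\phi)=(\log Af,A\phi)-(\log f,\phi)$. Equivalently,
\begin{equation}\label{weak}
 \big(\log f,(I-A^2)\phi\big)=\big(\log Af-A\log f,A\phi\big)
 -\big(\psi_b'(Af),A\phi-\phi\big)-\big(\psi_b'(Af),\phi\big).
\end{equation}
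We show that each term on the right is $o(\eps^2\delta)$.

The first term is $O(\eps^2\delta^2)$, because $0\le\log Af-A\log f\lesssim A(f^2)-(Af)^2$.

For the second, $\|\psi_b'(Af)\|\lesssim\dist(Af,\NN)$, which is $O(\eps\delta)$ in~$L^2(B_1)$. Moreover, $\|A\phi-\phi\|_2\lesssim\eps^2+\eps\delta$.

For the third, let $g'(x)\in\NN$ be nearest to~$Af(x)$, and let $r:=Af-g'$. Pointwise, $\psi_b'(Af)=r/g'+\K r+O(r^2)$. The linear part is orthogonal to~$W(\Q g')$, by Proposition~\ref{prop:ground}. Hence
\[
 |\langle\psi_b'(Af),W(Q_j)\rangle|\lesssim\|r\|^2+\|r\|\,|Q_j-\Q g'|
 \lesssim\|r\|^2+\|f-Af\|^2+\|f-\varphi_\eps*f\|^2 .
\]
By~\eqref{coercive} and~\eqref{cmp1}, the integral of this over~$B_{3/4}$ is $O(\eps^2\delta^2)$.

On the left of~\eqref{weak}, the contribution of~$\phi'$ is $\int\big(A(\phi'\log f)-A\phi'\,A\log f\big)$. By the Cauchy-Schwarz inequality for covariances, its modulus is at most
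\[
 \eps^2\Big(\int d_\eps(\phi')\Big)^{1/2}\Big(\int_{B_1}d_\eps(\log f)\Big)^{1/2}\lesssim\eps^2\delta^2 .
\]
In the remaining term we may replace $\log f$ by $\log f-\log g_j$. We have $(\log f-\log g_j)/\delta\to v/g$ in~$L^1$, and $\eps^{-2}(I-A^2)\zeta\to-\frac1{12}(p\cdot\nabla)^2\zeta$ uniformly. Dividing~\eqref{weak} by~$\eps^2\delta$, we obtain
\[
 \int_{B_{3/4}}\int_{\S}\frac{v\chi}{g}\,(p\cdot\nabla)^2\zeta\d p\d x=0 .
\]
This is a system for~$v$ with constant coefficients. Its symbol is the quadratic form $\chi\mapsto\int(k\cdot p)^2\chi^2/g$ on~$\mathrm T_g\NN$, which is positive definite for $k\ne0$. So the system is elliptic, uniformly in~$g$. Therefore $v$ is smooth and $\sup_{B_{1/2}}\|\nabla v\|\lesssim1$.

\emph{Step 3 (Conclusion).} Choose $\tilde g_j\in\NN$ with $(\tilde g_j-g_j)/\delta_j\to v(0)$. For large~$j$,
\[
 \theta^{-3}\int_{B_{2\theta}}\|f_j-\tilde g_j\|^2\lesssim\theta^2\delta_j^2,
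 \qquad\text{and hence}\qquad\X_j(2\theta)\lesssim\theta^{-1}\delta_j^2 .
\]
We apply Lemma~\ref{lem:hybrid} on~$B_{2\theta}$ with $\sigma=\theta^{3/2}$, which is allowed for large~$j$. It gives $\X_j(\theta)\le C\theta^{1/2}\delta_j^2$, with $C$ independent of~$\theta$. For small~$\theta$, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:unif}}

\emph{Step 1 (Radii larger than~$\eps$).}
Let $\eta:=\min(\eta_1,1)/8$ and $\eps_*:=\min(\eps_1,1)/6$, and define~$\alpha$ by $\theta^{4\alpha}=1/2$. For $x\in B_{r_0/2}(x_0)$ we have $\X(x,r_0/2)\le8\eta$. We iterate Lemma~\ref{lem:decay} as long as the radius exceeds~$\eps/\eps_1$, and find
\[
 \X(x,r)\lesssim(r/r_0)^{4\alpha}\qquad\text{for }\eps\le r\le r_0/2 .
\]
Let $g_{x,r}\in\NN$ attain the minimum in~$\X(x,r)$. Comparing these elements on overlapping balls and summing over dyadic radii, we get
\begin{equation}\label{chain}
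 \|g_{x,r}-g_{y,3\eps}\|\lesssim(r/r_0)^{2\alpha}
 \qquad\text{if }y\in B_r(x)\subseteq B_{r_0/2}(x_0),\ r\ge\eps .
\end{equation}
The same bound holds in~$L^\infty(\S)$, since the two distances are equivalent on~$\NN$.

\medskip\noindent\emph{Step 2 (The scale of one rod).}
Let $g:=g_{y,3\eps}$ and $\beta(x):=\int_{\S}A|f-g|(x,p)\d p$. Both $f$ and~$g$ satisfy~\eqref{EL}, so $|f-g|\le e^\mu T|f-g|\le e^\mu A\beta$ in~$\Sigma$. We apply~$A$ again and integrate in~$p$. In polar coordinates this gives, for a.e.~$x\in B_{3\eps/2}(y)$,
\[
 \beta(x)\lesssim\int_{B_\eps}\frac{\beta(x+x')}{\eps|x'|^2}\d x'
 \lesssim\Big(\eps^{-3}\int_{B_{5\eps/2}(y)}\beta^4\Big)^{1/4}
 \lesssim\Big(\eps^{-3}\int_{B_{3\eps}(y)}\|f-g\|^2\Big)^{1/4}.
\]
Here we have used H\"older's inequality and the boundedness of~$\beta$. By Step~1, $|f-g|\lesssim(\eps/r_0)^\alpha$ a.e. in $B_\eps(y)\times\S$. Together with~\eqref{chain}, this proves~\eqref{holder}.

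\medskip\noindent\emph{Step 3 (Uniform convergence).}
Let $f_\eps\to f_0=g_{n_0}$ in~$L^1$, and hence in~$L^2$. By Theorem~\ref{th:Gamma}, $E_\eps(f_\eps)\to E_0(f_0)$. Applying~\eqref{liminf} to the complement of a closed ball~$\overline B$, we deduce
\[
 \limsup_{\eps\to0}\int_Be_\eps(f_\eps)
 \le\frac1{24}\int_B\int_{\S}\frac{|p\cdot\nabla f_0|^2}{f_0}\lesssim\int_B|\nabla n_0|^2 .
\]
By the Poincar\'e inequality, the excess of~$f_\eps$ therefore satisfies
\[
 \limsup_{\eps\to0}\X(x_0,r_0)\lesssim r_0^{-1}\int_{B_{r_0}(x_0)}|\nabla n_0|^2 .
\]
If $x_0\in\Omega\setminus S[n_0]$, we can choose~$r_0$ so that~\eqref{holder} holds for all small~$\eps$.

Fix a ball $B_r(x)\subseteq B_{r_0/2}(x_0)$. The elements of~$\NN$ that attain the minimum in~\eqref{holder} converge uniformly along subsequences, and $f_0$ satisfies the same bound with respect to their limit. Hence
\[
 \limsup_{\eps\to0}\|f_\eps-f_0\|_{L^\infty(B_r(x)\times\S)}\le2C(r/r_0)^\alpha .
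\]
We cover $B_{r_0/4}(x_0)$ by finitely many such balls and let $r\to0$. This gives uniform convergence near~$x_0$, and so on every compact subset of $\Omega\setminus S[n_0]$.\qed

\begin{thebibliography}{99}\small

\bibitem{BG} S.~Bachmann and F.~Genoud. Mean-field limit and phase transitions for nematic liquid crystals in the continuum. arXiv:1508.05025.

\bibitem{Ball} J.~M.~Ball. Axisymmetry of critical points for the Onsager functional. arXiv:2008.04009.

\bibitem{BZ} J.~M.~Ball and A.~Zarnescu. Orientability and energy minimization in liquid crystal models. \emph{Arch. Ration. Mech. Anal.} 202 (2011).

\bibitem{Brezis} H.~Brezis. How to recognize constant functions. Connections with Sobolev spaces. \emph{Russian Math. Surveys} 57 (2002).

\bibitem{BDM} A.~Budhiraja, P.~Dupuis and V.~Maroulas. Variational representations for continuous time processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 47 (2011).

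\bibitem{CT} G.~Canevari and J.~M.~Taylor. H\"older regularity and convergence for a non-local model of nematic liquid crystals in the large-domain limit. arXiv:2101.10288.

\bibitem{CL} A.~Contreras and X.~Lamy. Singular perturbation of manifold-valued maps with anisotropic energy. \emph{Anal. PDE} 15 (2022).

\bibitem{CFM} D.~Cordero-Erausquin, M.~Fradelizi and B.~Maurey. The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. \emph{J. Funct. Anal.} 214 (2004).

\bibitem{CM} R.~N.~P.~Creyghton and B.~M.~Mulder. Scratching a 50-year itch with elongated rods. \emph{Mol. Phys.} 116 (2018).

\bibitem{Frank} F.~C.~Frank. On the theory of liquid crystals. \emph{Discuss. Faraday Soc.} 25 (1958).

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988).

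\bibitem{HKL} R.~Hardt, D.~Kinderlehrer and F.-H.~Lin. Existence and partial regularity of static liquid crystal configurations. \emph{Comm. Math. Phys.} 105 (1986).

\bibitem{HL} R.~Hardt and F.-H.~Lin. Mappings minimizing the $L^p$ norm of the gradient. \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem{JKT} S.~Jansen, T.~Kuna and D.~Tsagkarogiannis. Virial inversion and density functionals. \emph{J. Funct. Anal.} 284 (2023).

\bibitem{LW} Y.~Liu and W.~Wang. The Oseen-Frank limit of Onsager's molecular theory for liquid crystals. \emph{Arch. Ration. Mech. Anal.} 227 (2018).

\bibitem{Luckhaus} S.~Luckhaus. Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \emph{Indiana Univ. Math. J.} 37 (1988).

\bibitem{McCann} R.~J.~McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128 (1997).

\bibitem{Odijk} T.~Odijk. Elastic constants of nematic solutions of rod-like and semi-flexible polymers. \emph{Liq. Cryst.} 1 (1986).

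\bibitem{Onsager} L.~Onsager. The effects of shape on the interaction of colloidal particles. \emph{Ann. N. Y. Acad. Sci.} 51 (1949).

\bibitem{PS} A.~Poniewierski and J.~Stecki. Statistical theory of the elastic constants of nematic liquid crystals. \emph{Mol. Phys.} 38 (1979).

\bibitem{Priest} R.~G.~Priest. Theory of the Frank elastic constants of nematic liquid crystals. \emph{Phys. Rev. A} 7 (1973).

\bibitem{RM} R.~van Roij and B.~Mulder. High-density scaling solution to the Onsager model of lyotropic nematics. \emph{Europhys. Lett.} 34 (1996).

\bibitem{Straley} J.~P.~Straley. Frank elastic constants of the hard-rod liquid crystal. \emph{Phys. Rev. A} 8 (1973).

\bibitem{Taylor} J.~M.~Taylor. Oseen-Frank-type theories of ordered media as the $\Gamma$-limit of a non-local mean-field free energy. \emph{Math. Models Methods Appl. Sci.} 28 (2018).

\bibitem{Vollmer} M.~A.~C.~Vollmer. Critical points and bifurcations of the three-dimensional Onsager model for liquid crystals. \emph{Arch. Ration. Mech. Anal.} 226 (2017).

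\end{thebibliography}
\end{document}
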